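\documentclass[journal,final,letterpaper,onecolumn,12pt]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{\bf Theorem}
\newtheorem{cor}{\bf Corollary}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{example}{\bf Example}
\newcommand{\vn}{\circledast}
\newcommand{\cn}{\boxtimes}
\newcommand{\Il}{{\textstyle\int\!\lambda}}
\newcommand{\Ir}{{\textstyle\int\!\rho}}
\newcommand{\BEC}{\mathrm{BEC}}

\begin{document}

\title{Matching Without the Gaussian Assumption: Irregular LDPC Codes Achieve Capacity Under Iterative Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The area under the mean squared error (MSE) curve of an inner code limits the rate of the outer code in a serial concatenation. It is shown that, for every inner code, this limit is approached under iterative decoding by explicit irregular low-density parity-check (LDPC) ensembles. Nothing is assumed about the distribution of the messages, and no spatial coupling is used. In particular, one sequence of degree distributions achieves capacity under belief propagation on all binary memoryless symmetric channels of a given capacity. At a gap $\varepsilon$ to capacity it uses degrees $e^{O(1/\varepsilon)}$ and $O(1/\varepsilon^2)$ iterations, and both orders are proved to be optimal for such universal sequences. The conjectured lower bound of order $1/\varepsilon$ on the number of iterations is also proved for LDPC ensembles on every such channel.
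\end{abstract}

\section{Introduction}

Transfer charts turn the design of a concatenated code into the fitting of one curve to another. For erasure messages, the method is justified by the area theorem of Ashikhmin {\em et al} \cite{AKB}. Bhattad and Narayanan \cite{BN} gave a Gaussian counterpart, based on the identity of Guo {\em et al} \cite{Guo}. They showed that the area under the MSE curve of an inner code determines an upper bound $R_{outer}^{max}$ on the outer rate. Assuming that all log likelihood ratios (LLRs) are Gaussian, they deduced that an outer code must be matched to the inner code in order to meet this bound. Actual messages are not Gaussian, however, and the argument does not produce a matched code.

M\'easson {\em et al} \cite{MMU} proved that matching is necessary, without the Gaussian assumption, for LDPC ensembles on binary memoryless symmetric (BMS) channels. They pointed to two problems that remained. The first is to find degree distributions that achieve capacity under belief propagation (BP). These are known for the binary erasure channel (BEC) \cite{Luby}. On other channels, numerical designs come very close to capacity \cite{RSU,Chung}, but the proofs that we know of require spatial coupling \cite{KRU,KYMP,Kasai}. Liu and Urbanke \cite{LU} showed that many of the sequences designed for the BEC fail on other channels of the same capacity. The second problem is the conjecture of Khandekar and McEliece \cite{KM} that a gap $\varepsilon$ to capacity requires on the order of $1/\varepsilon$ iterations. Sason and Wiechman \cite{SW} proved this lower bound for the BEC, when the fraction of degree two bit nodes does not vanish.

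Here we solve the first problem and prove the lower bound in the second. Our main result, Theorem \ref{thm:main}, is that for every inner code the supremum of the rates of iteratively decodable irregular LDPC outer codes equals $R_{outer}^{max}$. For BMS channels, including the AWGN channel and the binary symmetric channel, the degree distributions depend only on the capacity (Theorem \ref{thm:bms}). We also determine the cost of this universality: degrees $e^{\Theta(1/\varepsilon)}$ and $\Theta(1/\varepsilon^2)$ iterations (Theorems \ref{thm:bms} and \ref{thm:lower}).

The construction spreads the edges uniformly over a long range of degrees. The information gained on an edge then becomes a telescoping sum at both the bit nodes and the check nodes, whatever the message densities are. Distributions with slowly varying coefficients appear, for the BEC, in the self-matched ensembles of Pfister and Sason \cite{PS}. The decoder recovers the bits roughly in decreasing order of degree, an effect observed by Luby {\em et al} \cite{Luby2}.

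Sections \ref{sec:not} and \ref{sec:meas} fix the notation and the measures. Section \ref{sec:area} contains an area property for arbitrary messages and the lower bound on iterations. Matched outer codes are constructed in Section \ref{sec:match}. Section \ref{sec:bms} treats BMS channels, and Section \ref{sec:conc} states what is left open.

\section{Notation}
\label{sec:not}

A {\em density} is the law of the LLR of a BMS channel given the input $+1$. We identify it with the channel. The useless and the perfect densities are $\Delta_0$ and $\Delta_\infty$, and $\BEC(\eta)=\eta\Delta_0+(1-\eta)\Delta_\infty$. The bit node and check node operations on densities are written $\vn$ and $\cn$. Both are bilinear and preserve the degradation order \cite[Ch.~4]{RU}.

An {\em ensemble} is a standard irregular LDPC ensemble, with edge perspective polynomials $\lambda(t)=\sum\lambda_it^{i-1}$ and $\rho(t)=\sum\rho_jt^{j-1}$. We put $\Il=\sum\lambda_i/i$ and $\Ir=\sum\rho_j/j$. The design rate is $R=1-\Ir/\Il$, the average check degree is $1/\Ir$, and the fraction of bits of degree $i$ is $\Lambda_i=\lambda_i/(i\Il)$. For densities, $\lambda(y)=\sum\lambda_iy^{\vn(i-1)}$ and $\rho(x)=\sum\rho_jx^{\cn(j-1)}$. The function
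\[
r(\xi)=\rho(1-\xi),\qquad 0\le\xi\le1,
\]
is convex and nonincreasing, and its integral is $\Ir$.

An {\em inner code} is an arbitrary channel whose input is a block $\vec X\in\{\pm1\}^m$. It includes the inner encoder or mapper as well as the physical channel. The outer codeword is randomly interleaved and cut into such blocks, which are transmitted independently. As in \cite{KMM}, the bits are first multiplied by independent uniform signs known to the receiver, so that all messages are symmetric. We write $\vec Z$ for the output of a block together with its signs, and take $\vec X$ to be uniform.

Suppose that every bit of a block is also observed through an independent channel $a$. We let $T(a)$ be the extrinsic density of the {\em a posteriori} probability decoder, averaged over the $m$ positions. The map $T$ preserves degradation. A BMS channel $c$ is the case $m=1$, $T(a)=c$.

For large block length, iterative decoding is described by density evolution \cite{RU,KMM}. Starting from $y_0=\Delta_0$,
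\begin{equation}
\label{eq:de}
a_\ell=\sum_i\Lambda_iy_\ell^{\vn i},\qquad c_\ell=T(a_\ell),\qquad
x_{\ell+1}=c_\ell\vn\lambda(y_\ell),\qquad y_{\ell+1}=\rho(x_{\ell+1}).
\end{equation}
By induction, each of these sequences improves with $\ell$ in the degradation order. Let $H_\ell$ be the conditional entropy of a bit observed through $c_\ell\vn a_\ell$. We say that decoding {\em succeeds} if $H_\ell\to0$, which is equivalent to the bit error probability tending to zero.

\section{Measures}
\label{sec:meas}

For an LLR $L$ with density $x$, let $H(x)=E\log_2(1+e^{-L})$ be the entropy and $B(x)=Ee^{-L/2}$ the Bhattacharyya parameter. For $k\ge1$ let
\[
M_k(x)=E\tanh^{2k}(L/2),\qquad \phi_k(x)=1-M_k(x).
\]
Then $\phi=\phi_1$ is the MSE measure of \cite{BN}. The sequence $\phi_k$ is nondecreasing in $k$, and $\phi_k\le k\phi$.

We use the following standard facts; see \cite[Ch.~4]{RU} and \cite[Sec.~II]{KYMP}. The measures $H$, $B$ and $\phi_k$ are linear under mixtures and increase under degradation. The numbers $M_k(x)$ determine $x$. Densities form a weakly compact set, on which $H$, $M_k$, $\vn$ and $\cn$ are continuous. Moreover,
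\begin{gather}
M_k(x\cn y)=M_k(x)M_k(y),\qquad B(x\vn y)=B(x)B(y),\qquad
\phi\le H\le B\le\sqrt\phi, \label{eq:basic}\\
H(x)=\sum_{k\ge1}w_k\phi_k(x),\qquad w_k=\frac1{2k(2k-1)\ln2},\qquad\sum_kw_k=1,\label{eq:series}\\
H(x\vn y)+H(x\cn y)=H(x)+H(y).\label{eq:dual}
\end{gather}
These imply
\begin{equation}
\label{eq:prod}
H(y^{\vn i})\le\phi(y)^{i/2},\qquad
H(x\vn y)=\sum_kw_k\phi_k(x)\phi_k(y)\ge H(x)H(y),
\end{equation}
where the last step is Chebyshev's sum inequality.

\subsection{Proposed Measure}

We measure the two messages on an edge jointly. The information that an observation $y$ adds about a bit already seen through $x$ is
\begin{equation}
\label{eq:J}
J(x,y)=H(x)-H(x\vn y)=H(x\cn y)-H(y)=\sum_kw_k\phi_k(x)M_k(y).
\end{equation}
It is nonnegative and linear under mixtures in each argument. The progress of one iteration will be measured by
\[
D_\ell=J(x_\ell,y_\ell)-J(x_{\ell+1},y_\ell)\ge0,\qquad \ell\ge1.
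\]

\begin{lemma}
\label{lem:sum}
For every ensemble and inner code, $\sum_{\ell\ge1}D_\ell\le\Ir$.
\end{lemma}
\begin{IEEEproof}
By (\ref{eq:basic}), $M_k(y_\ell)=r(\phi_k(x_\ell))$. Hence
\[
D_\ell=\sum_kw_k\,r(\phi_k(x_\ell))\,[\phi_k(x_\ell)-\phi_k(x_{\ell+1})].
\]
For each $k$, the sum over $\ell$ is a lower Riemann sum of $r$ on a subinterval of $[0,1]$.
\end{IEEEproof}

\section{Area Property}
\label{sec:area}

Let $\vec Y$ be an observation of $\vec X$ through an AWGN channel with signal to noise ratio $\gamma$, and let $\phi(\vec X|\vec Y,\vec Z,\gamma)$ be the minimum MSE per bit. Theorem 1 of \cite{BN} states that
\begin{equation}
\label{eq:A}
A:=\frac1{\ln4}\int_0^\infty\phi(\vec X|\vec Y,\vec Z,\gamma)\,d\gamma=\frac1mH(\vec X|\vec Z),
\end{equation}
and the bound of \cite[Lemma 1]{BN} is $R_{outer}^{max}=1-A$. We will also use the erasure curve $f(\eta)=H(T(\BEC(\eta)))$. It is a polynomial, nondecreasing on $[0,1]$, and the area theorem of \cite{AKB} gives $\int_0^1f=A$.

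In place of one approximate MSE chart, we use one exact chart for each $\phi_k$. In every chart the check node curve is $r$. Let $s_{k,\ell}$ be the area of the union of the rectangles $[0,\phi_k(x_t)]\times[0,M_k(y_t)]$, $1\le t\le\ell$. This staircase has its corners on the graph of $r$.

\begin{thm}
\label{thm:area}
For every ensemble, every inner code and every $\ell$,
\begin{equation}
\label{eq:area}
\sum_kw_k\,(\Ir-s_{k,\ell})\le(R_{outer}^{max}-R+H_\ell)\Il .
\end{equation}
In particular, successful decoding implies $R\le R_{outer}^{max}$.
\end{thm}
\begin{IEEEproof}
Give the $m$ bits of a block independent, known degrees with law $\Lambda$. Attach to each edge an independent observation of its bit through $y$. Let $G(y)$ be $1/m$ times the entropy of $\vec X$ given $\vec Z$ and all these observations. Then $G(y_0)=A$, and $G(y_\ell)\le H_\ell$ by subadditivity of entropy.

Replace $y_{t-1}$ by $y_t$ on one edge at a time. Let $z$ be the density of the bit on the current edge given everything except that edge. The replacement lowers the entropy of $\vec X$ by
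\[
J(z,y_t)-J(z,y_{t-1})=\sum_kw_k\phi_k(z)[M_k(y_t)-M_k(y_{t-1})].
\]
The brackets are nonnegative. So this expression can only increase if $z$ is computed with $y_{t-1}$ on all the other edges. Summing the latter densities over the edges and averaging over the degrees gives
\[
m\sum_ii\Lambda_i\,c_{t-1}\vn y_{t-1}^{\vn(i-1)}=\frac m{\Il}\,x_t .
\]
Therefore
\[
[G(y_{t-1})-G(y_t)]\Il\le\sum_kw_k\phi_k(x_t)[M_k(y_t)-M_k(y_{t-1})].
\]
Summing over $t\le\ell$ gives $(A-H_\ell)\Il\le\sum_kw_ks_{k,\ell}$. This is (\ref{eq:area}), because $\Ir=(1-R)\Il$. The left side of (\ref{eq:area}) is nonnegative, which gives the last claim.
\end{IEEEproof}

A staircase with few steps cannot fill the region under a convex curve. This gives the lower bound on the number of iterations.

\begin{cor}
\label{cor:iter}
Suppose $\rho_1=0$. Let $\varepsilon=R_{outer}^{max}-R$ and $P=\max_\xi\xi r(\xi)$. Then
\begin{equation}
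\label{eq:iter}
\varepsilon+H_\ell\ge\frac{1-R}{\ell+1}
\qquad\mbox{and}\qquad
\varepsilon+H_\ell\ge\frac{1-R}{4+11\,\ell P/\Ir}.
\end{equation}
\end{cor}
\begin{IEEEproof}
Since $r(1)=0$, we can write $r(\xi)=\int(t-\xi)_+\,d\nu(t)$ for a positive measure $\nu$ on $(0,1]$. Then $d\pi=t^2d\nu/(2\Ir)$ is a probability measure. Fix $k$ and the $\ell$ abscissae $\phi_k(x_1),\dots,\phi_k(x_\ell)$. For fixed abscissae, the area left uncovered by the staircase is linear in the curve.

Consider the curve $(t-\xi)_+$. The abscissae cut $[0,t]$ into at most $\ell+1$ intervals, and an interval of length $b$ leaves area $b^2/2$ uncovered. By the Cauchy--Schwarz inequality the total is at least $t^2/(2(\ell+1))$. Integrating against $\nu$ gives $\Ir-s_{k,\ell}\ge\Ir/(\ell+1)$.

Next let $n(t)$ be the number of abscissae in $(t/2,t)$. The same argument on $[t/2,t]$ gives uncovered area at least $t^2/(8(n(t)+1))$. For any $\xi\in[0,1]$,
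\[
P\ge\frac\xi2\,r\Big(\frac\xi2\Big)\ge\int_{\xi<t<2\xi}\frac\xi2\Big(t-\frac\xi2\Big)d\nu(t)\ge\frac38\,\pi\big((\xi,2\xi)\big)\Ir .
\]
Thus $\int n\,d\pi\le8\ell P/(3\Ir)$. Jensen's inequality now gives $\Ir-s_{k,\ell}\ge\Ir/(4+11\ell P/\Ir)$. Both claims follow from (\ref{eq:area}).
\end{IEEEproof}

By the first bound, reaching $H_\ell\le\varepsilon$ takes at least $(1-R)/(2\varepsilon)-1$ iterations. There is no condition on the channel or on the degree two bit nodes.

\section{Optimality of Matching}
\label{sec:match}

We now construct outer codes that meet the bound of Theorem \ref{thm:area}. The parameters are integers $d,K\ge4$, weights $2\ge g_4\ge\dots\ge g_K>0$, and a number $h_0$ with $H(T(\Delta_0))\le h_0\le1$. Put
\[
(j_0,\sigma_0)=\begin{cases}(3,\ 72/(1-h_0)^2)&\mbox{if }h_0<1,\\ (1,\ 6)&\mbox{if }h_0=1.\end{cases}
\]
Let $N=\lceil\sigma_0+\sum g_j\rceil$ and $\sigma=N-\sum g_j$, so that $\sigma_0\le\sigma<\sigma_0+1$. The ensemble is
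\begin{equation}
\label{eq:ens}
\lambda(t)=\frac1N\sum_{i=d+1}^{d+N}t^{i-1},\qquad
\rho(t)=\frac1N\Big(\sigma t^{j_0-1}+\sum_{j=4}^Kg_jt^{j-1}\Big).
\end{equation}
The checks of degree $j_0$ serve to start the decoder. With $S=\sum_{i=d+1}^{d+N}1/i$, we have $\Lambda_i=1/(iS)$ for $d<i\le d+N$, and
\begin{equation}
\label{eq:rate}
1-R=\frac{N\Ir}S=\frac1S\Big(\frac\sigma{j_0}+\sum_{j=4}^K\frac{g_j}j\Big).
\end{equation}
Since $x_1=T(\Delta_0)$, we have $\phi(x_\ell)\le h_0$ for all $\ell\ge1$. The next two lemmas bound the two terms of $D_\ell$ in terms of the MSE.

\begin{lemma}
\label{lem:bit}
Let $h>0$, $H(c)\le h$ and $d\ge\max(4,4/h)$. For every density $y$,
\[
N\,J(c\vn\lambda(y),y)\le h\,\phi(y).
\]
\end{lemma}
\begin{IEEEproof}
We may assume $h\le1$. Put $v_i=H(c\vn y^{\vn i})$ and $\mu=M_1(y)$. By the first form of (\ref{eq:J}), the left side is
\[
\sum_{i=d+1}^{d+N}(v_{i-1}-v_i)\le v_d .
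\]
It remains to show $v_d\le h(1-\mu)$, and we may assume $v_d>0$.

Keep only the term $k=1$ in the last form of (\ref{eq:J}). Since $w_1\ge1/2$ and $\phi\ge H^2$, this gives $v_i-v_{i+1}\ge\mu v_i^2/2$. Hence $1/v_{i+1}\ge1/v_i+\mu/2$, and so $v_d\le h/(1+2\mu)$. If $\mu\le1/2$, this is at most $h(1-\mu)$.

If $\mu>1/2$, then (\ref{eq:prod}) gives $v_d\le(1-\mu)^{d/2}\le2^{1-d/2}(1-\mu)$. This suffices because $d/2-1\ge1/h\ge\log_2(1/h)$.
\end{IEEEproof}

\begin{lemma}
\label{lem:check}
Let $\phi(x)\le h_0$ and $y=\rho(x)$. For $4\le n\le K$,
\[
N\,J(x,y)\ge g_n\,(1-M_1(x)^n).
\]
In particular, $N\,J(x,y)\ge g_K\,\phi(y)$.
\end{lemma}
\begin{IEEEproof}
We first show that
\begin{equation}
\label{eq:seed}
\sigma J(x,x^{\cn(j_0-1)})\ge6H(x).
\end{equation}
For $j_0=1$ this holds because $J(x,\Delta_\infty)=H(x)$. For $j_0=3$, let $p\in\{1,2,\dots,\infty\}$ be the number of indices $k$ with $\phi_k(x)\le(1+h_0)/2$. Put $Q=\sum_{k\le p}w_k\phi_k(x)$. Then
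\[
J(x,x\cn x)=\sum_kw_k\phi_k(x)(1-\phi_k(x))^2\ge(1-h_0)^2Q/4 .
\]
If $p$ is finite, then $1/2<\phi_{p+1}(x)\le2p\,\phi(x)$, and therefore
\[
\sum_{k>p}w_k\le\frac{w_1}{2p}\le2w_1\phi(x)\le2Q .
\]
So $H(x)\le3Q$, whether or not $p$ is finite, and (\ref{eq:seed}) follows.

By the second form of (\ref{eq:J}), $J(x,x^{\cn(j-1)})=H(x^{\cn j})-H(x^{\cn(j-1)})\ge0$. Discard the degrees $j>n$ and use $g_j\ge g_n$ for the others. The sum telescopes, and
\[
N\,J(x,y)\ge6H(x)+g_n[H(x^{\cn n})-H(x^{\cn3})]\ge g_nH(x^{\cn n}).
\]
The last step uses $g_n\le2$ and $H(x^{\cn3})\le3H(x)$. Finally, $H(x^{\cn n})\ge\phi(x^{\cn n})=1-M_1(x)^n$. The second claim follows from $M_1(y)=\rho(M_1(x))\ge M_1(x)^K$.
\end{IEEEproof}

To match a given inner code, we let the weights $g_j$ trace its erasure curve on a logarithmic scale.

\begin{thm}
\label{thm:main}
For every inner code, the supremum of the design rates of the ensembles for which decoding succeeds is
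\[
R_{outer}^{max}=1-\frac1{\ln4}\int_0^\infty\phi(\vec X|\vec Y,\vec Z,\gamma)\,d\gamma .
\]
More precisely, fix $0<\delta\le1/3$ and take in (\ref{eq:ens})
\[
h_0=f(1),\qquad d=\lceil4/\delta\rceil,\qquad g_j=f\Big(1-\frac{\ln j}{\ln K}\Big)+3\delta .
\]
Then decoding succeeds for all large $K$, and $R\to R_{outer}^{max}-3\delta$ as $K\to\infty$.
\end{thm}
\begin{IEEEproof}
The upper bound is Theorem \ref{thm:area}. Below, constants depend only on $\delta$ and the inner code. For large $K$ we have $\delta K\le N\le3K$, so $S=\ln K+O(1)$. Up to a vanishing error, (\ref{eq:rate}) is then a Riemann sum in the variable $\ln j/\ln K$. It tends to $\int_0^1f+3\delta=A+3\delta$, which gives the rate.

We claim that, for large $K$,
\begin{equation}
\label{eq:claim}
ND_\ell\ge\delta\,\phi(y_\ell)\qquad\mbox{for all }\ell\ge1 .
\end{equation}
Given this, Lemma \ref{lem:sum} implies $\phi(y_\ell)\to0$. Hence $H_\ell\le H(y_\ell)\to0$, as required.

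Fix $\ell$, and put $\xi=\phi(x_\ell)$, $\mu=M_1(y_\ell)=r(\xi)$ and $b=\ln(2/\delta)$. Let
\[
n=\min\{K,\ 4\lceil b/\xi\rceil\},
\]
with $n=K$ if $\xi=0$. Then $n\ge4$ and $n\xi\le4(b+1)$.

{\em Check nodes.} If $n<K$, then $(1-\xi)^n\le\delta/2$, and Lemma \ref{lem:check} gives $NJ(x_\ell,y_\ell)\ge g_n-\delta$. If $n=K$, we use the second claim of that lemma. In both cases
\begin{equation}
\label{eq:c}
NJ(x_\ell,y_\ell)\ge(g_n-\delta)\,\phi(y_\ell).
\end{equation}

We also need a lower bound on $\mu$. If $\xi>1/2$, then $n\le8(b+1)$ and $N\mu\ge\sigma(1-\xi)^{j_0-1}\ge1$. If $\xi\le1/2$, then $1-\xi\ge4^{-\xi}$, so
\[
N\mu\ge3\delta(n-3)(1-\xi)^n\ge\tfrac34\,\delta\,4^{-4(b+1)}\,n .
\]
Thus $\mu\ge\kappa n/K$ for a constant $\kappa>0$ that does not depend on $K$ or $\ell$.

{\em Inner decoder.} Call a bit {\em heavy} if its degree exceeds $K/n$. The fraction $\eta$ of bits that are not heavy satisfies
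\[
\eta\le\frac{\ln(K/n)}S\le1-\frac{\ln n}{\ln K}+O\Big(\frac1{\ln K}\Big).
\]
The heavy bits are almost determined by their {\em a priori} messages. Indeed, by (\ref{eq:prod}),
\[
\sum_{i>K/n}\Lambda_iH(y_\ell^{\vn i})\le\frac n{KS}\sum_{i\ge1}e^{-i\mu/2}\le\frac{2n}{KS\mu}\le\frac2{\kappa S}.
\]
Consider the extrinsic entropy of one bit in a block, and reveal the other heavy bits of that block. This lowers the entropy by at most the entropy of the revealed bits given their own {\em a priori} messages. On average, that is at most $2m/(\kappa S)$. Each of the other bits is revealed independently with probability $1-\eta$, so the remaining entropy, averaged over positions, is at most $f(\eta)$. Hence
\[
H(c_\ell)\le f(\eta)+\frac{2m}{\kappa S}\le f\Big(1-\frac{\ln n}{\ln K}\Big)+\delta=g_n-2\delta .
\]
The second inequality holds for all large $K$, uniformly in $\ell$, because $f$ is nondecreasing and uniformly continuous.

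{\em Bit nodes.} Since $g_n-2\delta\ge\delta$, Lemma \ref{lem:bit} applies with $h=g_n-2\delta$. It gives
\[
NJ(x_{\ell+1},y_\ell)\le(g_n-2\delta)\,\phi(y_\ell).
\]
Subtracting this from (\ref{eq:c}) proves (\ref{eq:claim}).
\end{IEEEproof}

Checks of degree one are used only when $T(\Delta_0)=\Delta_0$. They are then unavoidable, since without them (\ref{eq:de}) never leaves $\Delta_0$.

\begin{example}
Take a memoryless channel with a finite input alphabet, and let the inner encoder be any map from $\{\pm1\}^m$ to that alphabet. Then $mR_{outer}^{max}$ is the mutual information of the induced input distribution. So a single LDPC code with iterative demapping achieves this mutual information, whatever the labeling. Induced distributions become dense as $m$ grows, so the capacity of the channel can be approached as well.
\end{example}

\section{Capacity Achieving Codes over Memoryless Symmetric Channels}
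\label{sec:bms}

For a BMS channel the curve $f$ is flat, and constant weights suffice.

\begin{thm}
\label{thm:bms}
For each $0<h<1$ there is a constant $C$ with the following property. For every $0<\varepsilon<1$ there is an ensemble with $R\ge1-h-\varepsilon$, and with all degrees between $3$ and $e^{C/\varepsilon}$, for which BP decoding succeeds on every BMS channel of capacity at least $1-h$. On each of these channels,
\[
H_\ell\le\varepsilon\,4^{-2^t}\qquad\mbox{whenever }\ell\ge C/\varepsilon^2+t,\quad t=0,1,2,\dots
\]
\end{thm}
\begin{IEEEproof}
Take (\ref{eq:ens}) with
\[
h_0=h,\qquad d=\lceil6/h\rceil,\qquad g_4=\dots=g_K=h+1/\ln K .
\]
Constants depend only on $h$. We have $hK\le N\le2K+O(1)$, $S=\ln K+O(1)$ and $N\Ir=h\ln K+O(1)$. By (\ref{eq:rate}), $R=1-h-O(1/\ln K)$.

Let $H(c)\le h$. Lemmas \ref{lem:bit} and \ref{lem:check} give $ND_\ell\ge\phi(y_\ell)/\ln K$. By Lemma \ref{lem:sum},
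\[
\sum_{\ell\ge1}\phi(y_\ell)\le(N\Ir)\ln K=O(\ln^2K).
\]
The terms are nonincreasing, so $\phi(y_{\ell_0})\le1/4$ for some $\ell_0=O(\ln^2K)$ that does not depend on $c$.

Now suppose $\beta=\phi(y_\ell)\le1/4$. Using (\ref{eq:prod}) and $d-4\ge2/h\ge\log_2(2/h)$,
\[
\phi(y_{\ell+1})\le K\phi(x_{\ell+1})\le\frac KN\sum_{i\ge d}\beta^{i/2}\le\frac2h\,2^{4-d}\beta^2\le\beta^2 .
\]
Also $H_\ell\le S^{-1}\sum_{i\ge2}\beta^{i/2}/i\le\beta/S$. Therefore $H_{\ell_0+t}\le4^{-2^t}/S$. It remains to take $K=\lceil e^{C_1/\varepsilon}\rceil$ with a large enough constant $C_1$.
\end{IEEEproof}

These ensembles have no bit nodes of degree two, so the stability obstruction of \cite{LU} does not arise. Their degrees are very large. We show next that this cannot be avoided, even if the ensemble has to work on only two channels. For a BMS channel $c$ with $H(c)=h$, let
\[
v=\sum_kw_k(\phi_k(c)-h)^2=H(c\vn c)-h^2 .
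\]
If $v=0$, then $M_1(c)=M_2(c)$, so $|\tanh(L/2)|\in\{0,1\}$ and $c$ is an erasure channel. Thus $0<v\le1/4$ for every other channel.

\begin{thm}
\label{thm:lower}
Let $c$ be a BMS channel with $H(c)=h$ that is not an erasure channel. Suppose that an ensemble with $\rho_1=0$ and $R\ge1-h-\varepsilon$ succeeds on both $c$ and $\BEC(h)$. Then its average check degree satisfies
\[
\frac1{\Ir}\ge\frac12\exp\Big(\frac{hv^2}{48\,\varepsilon}\Big).
\]
If moreover $\varepsilon\le h/16$, then on either channel $H_\ell\le\varepsilon$ implies $\ell\ge h^2v^2/(1056\,\varepsilon^2)$.
\end{thm}
\begin{IEEEproof}
Since $\rho_1=0$, the function $r$ is a decreasing bijection of $[0,1]$. Put $q(u)=h\lambda(1-u)$. Density evolution on $\BEC(h)$ is the map $\xi\mapsto q(r(\xi))$, so success implies $q\le r^{-1}$. The area between these curves is
\[
\Gamma=\int_0^1(r^{-1}-q)=\Ir-h\Il\le\varepsilon\Il\le\frac\varepsilon h\Ir .
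\]
The main step is to show that $P=\max_\xi\xi r(\xi)$ satisfies
\begin{equation}
\label{eq:P}
P\le24\,\Gamma/v^2 .
\end{equation}

{\em A potential.} For a density $x$, put $y=\rho(x)$, $u_k=M_k(y)=r(\phi_k(x))$ and
\[
U(x)=\sum_i\frac{\lambda_i}iH(c\vn y^{\vn i})-\sum_kw_k\int_{u_k}^1r^{-1}(u)\,du .
\]
Up to sign and normalization, this is the potential of \cite{KYMP}. We show that $U\le0$, by the argument used there. If $x=\BEC(\xi)$, then $U(x)=\int_{r(\xi)}^1(q-r^{-1})\le0$.

Suppose that the maximum of $U$ is positive, and let $x$ attain it. Then $x$ is not an erasure density, so $\rho'(M_k(x))>0$ for all $k$. Let $x'=c\vn\lambda(y)$. By (\ref{eq:prod}),
\[
\frac d{dt}U\big((1-t)x+tx'\big)\Big|_{t=0}=\sum_kw_k\,\rho'(M_k(x))\,\big(M_k(x')-M_k(x)\big)^2 .
\]
Termwise differentiation is allowed because the $k$th term is $w_k$ times a polynomial in $t$ of bounded degree and bounded coefficients. Maximality forces $x'=x$, so $x\ne\Delta_\infty$ is a fixed point of density evolution on $c$. By induction every $y_\ell$ is degraded with respect to $y\ne\Delta_\infty$. Then $H_\ell\ge h\sum_i\Lambda_iH(y)^i>0$ for all $\ell$, contradicting success. Hence $U\le0$.

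{\em Proof of (\ref{eq:P}).} Let $P=\xi_*u_*$ with $u_*=r(\xi_*)$. For $j\ge2$ the function $\xi(1-\xi)^{j-1}$ decreases on $[1/2,1]$. So $0<\xi_*\le1/2$ and $r'(\xi_*)=-u_*/\xi_*$. By convexity and the definition of $P$,
\begin{equation}
\label{eq:tan}
u_*(2-\xi/\xi_*)\le r(\xi)\le u_*\xi_*/\xi .
\end{equation}
If $q(u_*)\le\xi_*/2$, then the triangle with vertices $(\xi_*/2,u_*)$, $(\xi_*,u_*)$ and $(\xi_*/2,3u_*/2)$ lies between the two curves. This gives $\Gamma\ge P/8$, which implies (\ref{eq:P}). We may therefore assume $\lambda(1-u_*)\ge q(u_*)>\xi_*/2$.

Let $\theta=v/6$ and $b_k=\phi_k(c)$. We evaluate $U$ at
\[
x=\xi_*\Delta_0+\theta\xi_*\,c+(1-\xi_*-\theta\xi_*)\Delta_\infty .
\]
Here $\phi_k(x)=\xi_*(1+\theta b_k)$, so (\ref{eq:tan}) gives
\begin{equation}
\label{eq:uk}
u_k=u_*(1-\theta b_k+e_k),\qquad0\le e_k\le\theta^2 .
\end{equation}
Put $\bar u=\sum_kw_ku_k=1-H(y)$. All the $u_k$ lie in the interval $[r((1+\theta)\xi_*),u_*]$. This interval has length at most $\theta u_*$, and on it $|r^{-1}-\xi_*|\le\theta\xi_*$. Hence
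\begin{equation}
\label{eq:loss}
\sum_kw_k\int_{u_k}^1r^{-1}-\int_{\bar u}^1r^{-1}=\sum_kw_k\int_{u_k}^{\bar u}(r^{-1}-\xi_*)\le\theta^2P .
\end{equation}

A check output is erased whenever one of its inputs comes from the component $\xi_*\Delta_0$. So $y=(1-u_*)\Delta_0+u_*z$ for some density $z$. Expand $y^{\vn i}$ by the binomial theorem. Keep the term with one factor $z$ exactly, and use $H(c\vn z^{\vn n})\ge hH(z)^n$ in the others. This gives
\[
H(c\vn y^{\vn i})\ge hH(y)^i+i(1-u_*)^{i-1}\,[H(c\vn y)-hH(y)].
\]
By (\ref{eq:prod}) and (\ref{eq:uk}), the bracket equals $\sum_kw_k(h-b_k)u_k$, which is at least $u_*(\theta v-\theta^2)>0$. Multiply by $\lambda_i/i$, sum over $i$, and use $\lambda(1-u_*)\ge\xi_*/2$. Together with (\ref{eq:loss}), this yields
\[
0\ge U(x)\ge\int_{\bar u}^1(q-r^{-1})+\frac P2(\theta v-\theta^2)-\theta^2P\ge-\Gamma+\frac{Pv^2}{24}.
\]
This proves (\ref{eq:P}). Consequently $P/\Ir\le24\varepsilon/(hv^2)$.

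{\em Degrees.} Let $\tau=\frac12\Ir$. Since $r(\xi)\le\min(1,P/\xi)$, we have $\Ir\le\tau+P\ln(1/\tau)$. Thus
\[
\ln\frac2{\Ir}\ge\frac{\Ir}{2P}\ge\frac{hv^2}{48\varepsilon}.
\]

{\em Iterations.} Suppose $H_\ell\le\varepsilon$. The second bound in (\ref{eq:iter}), with $1-R\ge h$, gives
\[
4+\frac{264\,\varepsilon\ell}{hv^2}\ge\frac h{2\varepsilon}.
\]
For $\varepsilon\le h/16$ we have $4\le h/(4\varepsilon)$, and the bound on $\ell$ follows.
\end{IEEEproof}

\section{Conclusion}
\label{sec:conc}

The rate given by the area under the MSE curve of an inner code is exactly the supremum of the rates that irregular LDPC outer codes achieve under iterative decoding. No Gaussian assumption is needed in either direction. In particular, ordinary irregular ensembles achieve the capacity of every BMS channel under BP, and they can do so universally. For universal ensembles with gap $\varepsilon$, the optimal degrees are $e^{\Theta(1/\varepsilon)}$, and the optimal number of iterations to reach bit entropy $\varepsilon$ is $\Theta(1/\varepsilon^2)$.

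Theorem \ref{thm:lower} does not apply to an ensemble designed for a single channel. We have not determined whether such a design can have degrees polynomial in $1/\varepsilon$ on the AWGN channel, or whether it can meet the $1/\varepsilon$ bound of Corollary \ref{cor:iter}.

\end{document}
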